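\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=.8in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\epsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tp}{\widetilde{p}}
\newcommand{\tA}{\widetilde{A}}

\title{Deterministically counting matchings\\ with no bound on the maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study deterministic algorithms for approximating the number of matchings
of a graph. Our main result is a $(1\pm\eps)$-approximation for every
$n$-vertex graph in quasi-polynomial time $n^{O(\log^2(n/\eps))}$. The best
earlier bound we know of is $\exp(O(\sqrt n\log^2 n))$. For planar graphs,
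and more generally for graphs of bounded degeneracy, we obtain a fully
polynomial approximation scheme.

The difficulty at large degree comes from ``nearly frozen'' vertices, which a
random matching almost always covers and through which correlations decay very
slowly. We handle them with vertex weights and ``local uniformity''
properties, which resemble those that Hayes, Vera and Vigoda used for
colorings of planar graphs.
\end{abstract}

\section{Introduction}

The monomer-dimer partition function of a graph $G$ at activity $\lambda>0$ is
\[
Z_G(\lambda)=\sum_{M}\lambda^{|M|},
\]
where $M$ ranges over the matchings of $G$. In particular $Z_G(1)$ is the
number of matchings. Computing it exactly is \#P-hard \cite{Valiant}, even for
planar graphs \cite{Jerrum}. We call $\widehat Z$ an \emph{$\eps$-approximation}
if $|\widehat Z/Z_G(\lambda)-1|\le\eps$. Jerrum and Sinclair \cite{JS} showed
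that a Markov chain yields an $\eps$-approximation for every graph in randomized
polynomial time. Whether randomness is needed is a long-standing question.

Bayati, Gamarnik, Katz, Nair and Tetali \cite{BGKNT} gave a deterministic
algorithm based on the decay of correlations. For fixed $\lambda$ and maximum
degree $\Delta$ it runs in time $(n/\eps)^{O(\sqrt\Delta\log\Delta)}$. This is a
fully polynomial approximation scheme (FPTAS) when $\Delta=O(1)$, but for
general graphs it gives only $\exp(O(\sqrt n\log^2n))$. Sinclair, Srivastava,
\v{S}tefankovi\v{c} and Yin \cite{SSSY} replaced the maximum degree by the
connective constant. Barvinok's interpolation method \cite{Barvinok}, with the
refinement of Patel and Regts \cite{PR}, gives a second algorithm for bounded
degree, again with $\sqrt\Delta$ in the exponent. For planar graphs, Yin and
Zhang \cite{YZ} showed how to turn strong spatial mixing into an FPTAS, but for
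matchings the rate of spatial mixing degrades with $\Delta$ even on trees.

The factor $\sqrt\Delta$ has a simple cause. In a $\Delta$-regular graph, a
uniformly random matching misses a given vertex with probability about
$\Delta^{-1/2}$ \cite{KK}. We call a vertex \emph{nearly frozen} if it is rarely
unmatched. The recursion behind \cite{BGKNT} contracts, at each vertex, by a
factor of about one minus the probability that the vertex is unmatched. Among
nearly frozen vertices it must therefore be run to depth at least $\sqrt\Delta$.

In this paper we remove the dependence on the maximum degree. To our knowledge it
was open whether the matchings of a general graph can be approximately counted
in deterministic quasi-polynomial time. Our main theorem shows that they can.

\begin{theorem}\label{thm:general}
There is a deterministic algorithm which, given any graph $G$ on $n$ vertices,
an activity $\lambda>0$ and $\eps\in(0,1)$, outputs an $\eps$-approximation to
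$Z_G(\lambda)$ in time $n^{O((1+\lambda)\log^2(n/\eps))}$.
\end{theorem}

For fixed $\lambda$ and $\eps\ge1/\mathrm{poly}(n)$ the running time is
$\exp(O(\log^3n))$. We do not obtain polynomial time for all graphs, but we do
for sparse graphs, however large their degrees. A graph is \emph{$d$-degenerate}
if each of its subgraphs has a vertex of degree at most $d$. Planar graphs are
$5$-degenerate.

\begin{theorem}\label{thm:planar}
There is a deterministic algorithm which, given a $d$-degenerate graph $G$ on
$n$ vertices ($d\ge1$), an activity $\lambda>0$ and $\eps\in(0,1)$, outputs an
$\eps$-approximation to $Z_G(\lambda)$ in time
$(n/\eps)^{O((1+\sqrt{\lambda d})\log 2d)}$. In particular, for every fixed
$\lambda$ there is an FPTAS for $Z_G(\lambda)$ on planar graphs.
\end{theorem}

This is the bound of \cite{BGKNT} with the degeneracy in place of the maximum
degree. It gives an FPTAS on every proper minor-closed class.

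Our approach has parallels in work on a different problem. Building on Hayes
\cite{Hayes}, Hayes, Vera and Vigoda \cite{HVV} sampled colorings of planar
graphs with far fewer than $\Delta$ colors, where frozen vertices are also the
obstacle. They weight the vertices by a principal eigenvector, so that the
weight of each neighborhood is under control. They prove a local uniformity
property by induction over levels defined by the weights. Finally, they sum
disagreements over paths, paying the operator norm and not the degree.

We use the last step for sparse graphs, and the first two have analogues here. In place of the eigenvector we take an approximate
positive solution $w$ of
\begin{equation}\label{eq:mf}
1/w_v=1+\lambda\, w(N(v)),
\end{equation}
and the level of a walk is, up to rounding, the total weight it has visited.
Local uniformity now says that a vertex $v$ is unmatched with probability
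comparable to $w_v$, and that this persists when vertices of small total weight
are deleted. The point is that nearly frozen vertices force long walks, but
deleting a nearly frozen vertex has a correspondingly small effect on the
others. These two effects balance exactly.

For Theorem \ref{thm:general} we introduce a parameter $t$ that measures how
strongly a walk avoids its past. At $t=0$ the usual recursion becomes
\eqref{eq:mf}, and at $t=1$ it is exact. For small $\lambda$, local uniformity
holds for all complex $|t|\le2$, so a short Taylor series in $t$ suffices.
Truncating a Taylor series in a region free of singularities is Barvinok's
method \cite{Barvinok}; here the expansion is about \eqref{eq:mf} and not about
$\lambda=0$. Expansions about a mean-field equation are familiar in statistical
physics, and \eqref{eq:mf} is a matrix scaling equation of the kind used for the
permanent in \cite{LSW}. For Theorem \ref{thm:planar} we keep only the paths of
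large weight and bound the others by an operator norm. Both arguments need a
small activity. We reach arbitrary $\lambda$ by rational extrapolation, using
the real-rootedness theory of Heilmann and Lieb \cite{HL} and Godsil
\cite{Godsil}.

Section \ref{sec:prelim} collects standard facts, and Section \ref{sec:weights}
constructs the weights. Section \ref{sec:general} treats general graphs at small
activity. Sparse graphs at small activity are treated in Section
\ref{sec:sparse}, and the uniformity property needed there is proved in Section
\ref{sec:sets}. In Section \ref{sec:comparison} we pass to arbitrary activities
and complete the proofs of both theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basic Notation}

Throughout, $n\ge2$ and all graphs are simple with at most $n$ vertices. For
$w:V\to\mathbb R$ and $S\subseteq V$ let $w(S)=\sum_{v\in S}w_v$. We write $S+v$
for $S\cup\{v\}$. In the two theorems $\lambda$ is a rational number with
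$O(\log n)$ bits, and we may take $\eps$ to be a power of $1/2$. In the
auxiliary statements, running times omit a factor polynomial in the bit-length
of the rational inputs.

For a graph $H$ and a vertex $v$ of $H$ let
\[
p_H(v)=p_H(v;\lambda)=Z_{H-v}(\lambda)/Z_H(\lambda).
\]
This is the probability that $v$ is unmatched when a matching $M$ is chosen with
probability proportional to $\lambda^{|M|}$. Splitting according to the partner
of $v$ gives
\begin{equation}\label{eq:rec}
\frac1{p_H(v)}=1+\lambda\sum_{u\in N_H(v)}p_{H-v}(u).
\end{equation}
In particular $1/(1+\lambda n)\le p_H(v)\le1$.

\subsection{From Probabilities to Counting}\label{sec:reduction}

Order the vertices of $G$ as $v_1,\dots,v_n$ and let
$G_i=G-\{v_1,\dots,v_{i-1}\}$. Then $Z_G=\prod_i1/p_{G_i}(v_i)$. Suppose that we
estimate each $p_{G_i}(v_i)$ within additive error
\begin{equation}\label{eq:delta}
\delta=\frac{\eps}{4n(1+\lambda n)}.
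\end{equation}
Each estimate then has relative error at most $\eps/4n$, and we obtain an
$\eps$-approximation to $Z_G$. Degeneracy does not increase when vertices are
deleted. So for both theorems it suffices to estimate a single $p_G(v)$ within
$\delta$.

\subsection{The Tree of Paths}

The \emph{tree of paths} of $G$ from $v$ has one node for each self-avoiding path
starting at $v$. The children of a path are its extensions by one vertex. The
next lemma is a form of results in \cite{HL,Godsil}.

\begin{lemma}\label{lem:stieltjes}
For every $G$ and $v$ there is a probability measure $\nu$ on $[0,\infty)$ such
that $p_G(v;\lambda)=\int(1+\lambda s)^{-1}\,d\nu(s)$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
Let $B$ be the matrix indexed by the tree of paths with $B_{PQ}=1$ and
$B_{QP}=-1$ whenever $Q$ is a child of $P$, and with all other entries zero. Let
$e$ be the unit vector at the root. Taking Schur complements shows that the root
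entries of $(I+\sqrt\lambda B)^{-1}$, for the tree and its subtrees, obey
\eqref{eq:rec}. Hence $p_G(v)=e^T(I+\sqrt\lambda B)^{-1}e$. Since $B$ is
skew-symmetric, the symmetric part of this inverse is $(I+\lambda B^TB)^{-1}$.
Take $\nu$ to be the spectral measure of $B^TB$ at $e$.
\end{proof}

\subsection{Operator Norm}

We need a weighted form of the bound on the operator norm of a sparse graph that
was used in \cite{Hayes,HVV}.

\begin{lemma}\label{lem:norm}
Let $Y$ be a real symmetric matrix supported on the edges of a $d$-degenerate
graph. If $\sum_uY_{uv}^2\le\theta$ for every $v$, then $\|Y\|\le2\sqrt{d\theta}$.
\end{lemma}

\begin{proof}
Orient the edges so that all out-degrees are at most $d$. Then $Y=Y_1+Y_1^T$,
where $Y_1$ keeps the entries $Y_{uv}$ with $u\to v$. By Cauchy--Schwarz,
\[
\|Y_1f\|^2=\sum_u\Big(\sum_{v:\,u\to v}Y_{uv}f_v\Big)^2
\le d\sum_vf_v^2\sum_uY_{uv}^2\le d\theta\|f\|^2.\qedhere
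\]
\end{proof}

\section{Weights}\label{sec:weights}

From here until the end of Section \ref{sec:sets} we assume $\lambda\le1/2$. The
\emph{slack} of a positive vector $w$ at a vertex $v$ is
\[
x_v=1/w_v-\lambda\,w(N(v)).
\]
Equation \eqref{eq:mf} says that all slacks equal $1$. Its solutions are the
critical points of
\begin{equation}\label{eq:Phi}
\Phi_G(w)=\sum_{v\in V}(w_v-\ln w_v)+\lambda\sum_{uv\in E}w_uw_v .
\end{equation}
A rough solution is enough for our algorithms.

\begin{lemma}\label{lem:weights}
In polynomial time we can compute a rational vector $w$ such that
$1/(n+1)\le w_v\le1$ and $|x_v-1|\le1/12$ for all $v$.
\end{lemma}

\begin{proof}
Write $r_v=1/w_v$ and $b_v=1+\lambda w(N(v))$, so that $x_v-1=r_v-b_v$. Start
with $w\equiv1$. While some $v$ has $|r_v-b_v|>1/12$, move $r_v$ by $1/24$
towards $b_v$. Each $r_v$ remains a multiple of $1/24$ in $[1,n+1]$. As a
function of $r=r_v$ alone, $\Phi_G$ equals $b_v/r+\ln r$ plus a constant, with
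derivative $(r-b_v)/r^2$. Each step therefore lowers $\Phi_G$ by at least
$1/(24(n+1))^2$. Since $\Phi_G\ge0$ and initially $\Phi_G\le n+n^2$, there are
$O(n^4)$ steps.
\end{proof}

\subsection{Basic Properties of the Weights}

Fix $w$ as in Lemma \ref{lem:weights}, with slacks $x_v$. Put
$X_{uv}=\lambda w_uw_v$ if $uv\in E$, and $X_{uv}=0$ otherwise. Then
$X_{uv}\le\lambda$, and the definition of the slack gives
\begin{equation}\label{eq:rowsum}
w_vx_v+\sum_{u\in N(v)}X_{vu}=1 .
\end{equation}
In particular the row sums of $X$ are at most $1$. We will also use that the
slacks determine the weights in a stable way.

\begin{lemma}\label{lem:harnack}
Let $y,y'$ be positive vectors on the same graph, with positive slacks
$s,s'$. If $1/\kappa\le s_v/s'_v\le\kappa$ for all $v$, then
$1/\kappa\le y_v/y'_v\le\kappa$ for all $v$.
\end{lemma}

\begin{proof}
Let $\mu$ be the largest of all the ratios $y_v/y'_v$ and $y'_v/y_v$. By symmetry
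assume $y_v=\mu y'_v$ for some $v$. Since $\mu y_u\ge y'_u$ for all $u$,
\[
s'_v+\lambda y'(N(v))=\mu/y_v=\mu s_v+\lambda\mu\,y(N(v))
\ge\mu s_v+\lambda y'(N(v)).
\]
Hence $\mu\le s'_v/s_v\le\kappa$.
\end{proof}

\section{General Graphs at Small Activity}\label{sec:general}

In this section we prove the following.

\begin{proposition}\label{prop:general}
Let $K\ge1$ be an integer and let $\lambda\le1/(128K)$. For any graph $G$ and
vertex $v$, we can compute $p_G(v)$ within additive error $4\sqrt n\,2^{-K}$ in
time $n^{O(K)}$.
\end{proposition}

Note that $\lambda\Delta$ may be as large as $n/(128K)$, so this range of
activities still includes graphs in which every vertex is nearly frozen.

Round the weights to integers $k_v=\lceil(n+1)w_v\rceil\ge1$, so that
\begin{equation}\label{eq:k}
w_v\le\frac{k_v}{n+1}\le2w_v .
\end{equation}
A \emph{state} is a pair $(v,z)$ with $v\in V$ and $z\in\mathbb Z_{\ge0}^V$. We
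think of $v$ as the current vertex of a walk, and of $z_u$ as the number of
earlier visits to $u$. The \emph{level} of the state is $k(z)=\sum_uk_uz_u$. Let
\[
L=8K(n+1).
\]
We define a rational function $q_t(v,z)$ of $t$ for every state, by downward
induction on the level. If $k(z)>L$, let $q_t(v,z)=1$. Otherwise, with $e_v$ the
unit vector at $v$, let
\begin{equation}\label{eq:q}
\frac1{q_t(v,z)}=w_v\big(x_v+t(1-x_v)\big)
+\sum_{u\in N(v)}X_{vu}\,(1-tz_u)\,q_t(u,z+e_v).
\end{equation}
By \eqref{eq:rowsum}, $q_0(v,z)=1$ for all states.

Let $\cD\subset\mathbb C$ be the closed disc having the real interval $[1/2,2]$
as a diameter. The proof rests on the following local uniformity property.

\begin{lemma}\label{lem:uniform}
For every state $(v,z)$, the function $q_t(v,z)$ has no pole in the disc
$|t|\le2$, and it maps this disc into $\cD$.
\end{lemma}

We first deduce the proposition and then prove the lemma.

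\begin{proof}[Proof of Proposition \ref{prop:general}]
There are three steps. We show that $w_vq_1(v,0)$ is close to $p_G(v)$, that
$q_1(v,0)$ is close to a Taylor polynomial, and that this polynomial can be
computed.

\medskip\noindent\emph{Step 1: the value at $t=1$.}
For $S\subseteq V$ and $v\notin S$, write $k(S)=\sum_{u\in S}k_u$ and
\[
p(v,S)=p_{G-S}(v),\qquad \tp(v,S)=w_v\,q_1(v,\mathbf 1_S).
\]
By Lemma \ref{lem:uniform}, $\tp(v,S)$ is a real number, at least $w_v/2$.
Suppose that $k(S)\le L$. At $t=1$ and $z=\mathbf 1_S$, the terms of \eqref{eq:q}
with $u\in S$ vanish. Dividing by $w_v$ gives
\[
\frac1{\tp(v,S)}=1+\lambda\sum_{u\in N(v)\setminus S}\tp(u,S+v),
\]
which is also the recursion \eqref{eq:rec} for $p(v,S)$. In particular
$\tp(v,S)\le1$.

Let $D(v,S)=|p(v,S)-\tp(v,S)|/\sqrt{p(v,S)\tp(v,S)}$. We claim that
\begin{equation}\label{eq:decay}
D(v,S)\le\sqrt{n+1}\,\exp\Big(-\frac{L-k(S)}{8(n+1)}\Big).
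\end{equation}
If $k(S)>L$, then $p(v,S)$ and $\tp(v,S)=w_v$ both lie in $[1/(n+1),1]$, and
\eqref{eq:decay} follows. Now let $k(S)\le L$. Write $p,\tp$ for the values at
$(v,S)$ and $p_u,\tp_u,D_u$ for the values at $(u,S+v)$, where
$u\in N(v)\setminus S$. If there is no such $u$ then $p=\tp=1$. Otherwise
$p-\tp=-\lambda p\tp\sum_u(p_u-\tp_u)$, and Cauchy--Schwarz gives
\[
D(v,S)\le\lambda\sqrt{p\tp}\sum_u\sqrt{p_u\tp_u}\,D_u
\le\Big(\lambda p\sum_up_u\Big)^{1/2}\Big(\lambda\tp\sum_u\tp_u\Big)^{1/2}\max_uD_u .
\]
The two factors are $\sqrt{1-p}\le1$ and $\sqrt{1-\tp}\le e^{-\tp/2}$. By
\eqref{eq:k} we have $\tp\ge w_v/2\ge k_v/(4(n+1))$. Since $k(S+v)=k(S)+k_v$,
inequality \eqref{eq:decay} follows by downward induction on the level. Taking
$S=\emptyset$,
\begin{equation}\label{eq:step1}
|p_G(v)-w_vq_1(v,0)|\le\sqrt{n+1}\,e^{-K}.
\end{equation}

\medskip\noindent\emph{Step 2: the Taylor series.}
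Write $q_t(v,0)=\sum_j\alpha_jt^j$. By Lemma \ref{lem:uniform} and Cauchy's
estimate, $|\alpha_j|\le2\cdot2^{-j}$. Together with \eqref{eq:step1} this gives
\[
\Big|p_G(v)-w_v\sum_{j=0}^K\alpha_j\Big|
\le\sqrt{n+1}\,e^{-K}+2\cdot2^{-K}\le4\sqrt n\,2^{-K}.
\]

\medskip\noindent\emph{Step 3: computing the coefficients.}
There are far too many states to list, so we treat the $z_u$ as indeterminates.
Let $\cR$ be the set of formal power series $\sum_jF_j(z)t^j$ in which each $F_j$
is a polynomial in $(z_u)_{u\in V}$ of degree at most $j$, with rational
coefficients. This is a ring containing $t$ and each $tz_u$. It is closed under
the substitutions $z\mapsto z+e_v$, and it contains the inverse of each of its
elements with $F_0=1$.

For $v\in V$ and integers $i\ge0$ define $Q_{v,i}\in\cR$ as follows. If $i>L$, let
$Q_{v,i}=1$. Otherwise let
\begin{equation}\label{eq:Q}
\frac1{Q_{v,i}(z)}=w_v\big(x_v+t(1-x_v)\big)
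+\sum_{u\in N(v)}X_{vu}\,(1-tz_u)\,Q_{u,\,i+k_v}(z+e_v).
\end{equation}
By \eqref{eq:rowsum} and downward induction on $i$, the right side has constant
term $1$, so the definition makes sense. Comparing with \eqref{eq:q}, the Taylor
series of $q_t(v,z)$ is $Q_{v,k(z)}$ evaluated at $z$. Thus
$\alpha_0,\dots,\alpha_K$ can be read off from $Q_{v,0}$ modulo $t^{K+1}$.

We compute the $n(L+1)$ series with $i\le L$, modulo $t^{K+1}$, in decreasing
order of $i$. Each has at most $(K+1)(n+1)^K$ coefficients, so this takes
$n^{O(K)}$ arithmetic operations.

It remains to bound the size of the numbers. Let $\Lambda$ be the least common
denominator of all the numbers $w_v(1-x_v)$ and $X_{uv}$. It has polynomially many
bits. Let the norm of a polynomial be the sum of the absolute values of its
coefficients, and let $h=\max(0,L+1-i)$. We claim that the coefficient of $t^j$ in
$Q_{v,i}$ lies in $\Lambda^{-jh}\mathbb Z[z]$ and has norm at most $8^{jh}$. This
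is clear for $h=0$. For $h\ge1$, write the right side of \eqref{eq:Q} as
$1+\sum_{j\ge1}R_jt^j$. A substitution $z\mapsto z+e_v$ multiplies the norm of a
polynomial of degree $j$ by at most $2^j$, and $\sum_uX_{vu}\le1$. By induction,
$R_j$ lies in $\Lambda^{-jh}\mathbb Z[z]$ and has norm at most
$(4\cdot8^{h-1})^j$. The coefficient of $t^j$ in the inverse is a signed sum of at
most $2^j$ products $R_{j_1}\cdots R_{j_r}$ with $j_1+\dots+j_r=j$, which proves
the claim. Hence the bit-length of all numbers is polynomial in $K$ and the input
size.
\end{proof}

We now prove the uniformity property. By \eqref{eq:rowsum}, one step of the
recursion moves the value at $v$ only a fraction of about $w_v$ of the way towards
$1$. However, the perturbation caused by the past of the walk carries the same
factor $w_v$.

\begin{proof}[Proof of Lemma \ref{lem:uniform}]
The disc $\cD$ is convex and contains $\{\xi:|\xi-1|\le1/2\}$. The map
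$\xi\mapsto1/\xi$ sends $\cD$ onto itself, since it preserves the real axis, swaps
$1/2$ and $2$, and fixes $1$.

Fix $|t|\le2$. We use downward induction on the level, the case $k(z)>L$ being
trivial. Let $k(z)\le L$ and write $q_u=q_t(u,z+e_v)\in\cD$. Since
$X_{vu}=\lambda w_vw_u$, we can rewrite \eqref{eq:q} as
\begin{equation}\label{eq:convex}
\frac1{q_t(v,z)}=w_vx_v\,\xi+\sum_{u\in N(v)}X_{vu}\,q_u,
\qquad
\xi=1+\frac t{x_v}\Big(1-x_v-\lambda\sum_{u\in N(v)}w_uz_uq_u\Big).
\end{equation}
By \eqref{eq:k},
\[
\lambda\sum_uw_uz_u\le\frac{\lambda L}{n+1}=8K\lambda\le\frac1{16}.
\]
As $|q_u|\le2$ and $|x_v-1|\le1/12$, we get
\[
|\xi-1|\le2\cdot\frac{12}{11}\Big(\frac1{12}+\frac2{16}\Big)=\frac5{11}<\frac12,
\]
so $\xi\in\cD$. By \eqref{eq:rowsum}, the first expression in \eqref{eq:convex}
is a convex combination of points of $\cD$. It therefore lies in $\cD$. In
particular it is nonzero, and its inverse lies in $\cD$.
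\end{proof}

\section{Sparse Graphs at Small Activity: Setup}\label{sec:sparse}

For sparse graphs the activity need not shrink as the accuracy grows.

\begin{proposition}\label{prop:sparse}
Let $G$ be $d$-degenerate, let $\lambda\le1/(10^5d)$ and let $\delta\in(0,1)$. For
any vertex $v$, we can compute $p_G(v)$ within additive error $\delta$ in time
$(n/\delta)^{O(\log2d)}$.
\end{proposition}

The row sums of $X$ may be very close to $1$, but in a sparse graph its operator
norm is small. To exploit this we must compare the true influence of a path with
the product of the entries of $X$ along it. This requires a uniformity property for
sets of vertices.

\begin{lemma}\label{lem:sets}
Let $G$ be any graph and let $\lambda\le1/2$. For every $S\subseteq V$,
\[
\frac{Z_{G-S}}{Z_G}\le6^{|S|}\prod_{v\in S}w_v .
\]
\end{lemma}

The left side is the probability that all of $S$ is unmatched. We prove Lemma
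\ref{lem:sets} in Section \ref{sec:sets} and assume it for now.

\begin{proof}[Proof of Proposition \ref{prop:sparse}]
Consider the tree of paths from $v_0=v$. For a path $P=(v_0,\dots,v_\ell)$ let
$|P|=\ell$, let $P_i=(v_0,\dots,v_i)$, and let $P^-=P_{\ell-1}$. Put
\[
X(P)=\prod_{i=1}^\ell X_{v_{i-1}v_i},\qquad
p(P)=p_{G-\{v_0,\dots,v_{\ell-1}\}}(v_\ell),\qquad
A(P)=\prod_{i=0}^\ell p(P_i).
\]
The last product telescopes to $Z_{G-V(P)}/Z_G$. So Lemma \ref{lem:sets} gives
\begin{equation}\label{eq:AX}
\lambda^{\ell}A(P)^2\le36^{\ell+1}w_{v_0}w_{v_\ell}X(P)\le36^{\ell+1}X(P).
\end{equation}

Let $\gamma=1/(2\ln(10^5d))$, and let $Y$ be the matrix with entries
$X_{uv}^{1-\gamma}$. Since $X_{uv}\le\lambda$ and the row sums of $X$ are at
most $1$,
\[
\sum_uY_{uv}^2\le\lambda^{1-2\gamma}\le\frac{e}{10^5d}.
\]
Lemma \ref{lem:norm} gives $\|Y\|\le2\sqrt{e/10^5}\le1/72$. Bounding paths by
walks, we obtain
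\begin{equation}\label{eq:pathsum}
\sum_P36^{|P|}X(P)^{1-\gamma}\le\sum_{\ell\ge0}36^\ell\sqrt n\,\|Y\|^\ell\le2\sqrt n .
\end{equation}

\medskip\noindent\emph{The algorithm.}
Let $\tau=(\delta^2/(72n^2))^{\lceil1/\gamma\rceil}$, and let $\cT$ be the set of
paths with $X(P)\ge\tau$. Since $X(P)$ decreases as $P$ is extended, $\cT$ is a
subtree containing the root. Let $\partial\cT$ be the set of children of nodes
of $\cT$ that are not themselves in $\cT$. Define $\tp(P)=0$ on $\partial\cT$, and
\[
\frac1{\tp(P)}=1+\lambda\sum_{Q\text{ a child of }P}\tp(Q)\qquad(P\in\cT).
\]
We output the value of $\tp$ at the root $P_0$.

By \eqref{eq:pathsum}, $|\cT|\le2\sqrt n/\tau=(n/\delta)^{O(\log2d)}$, and we can
list $\cT$ by depth-first search. Each $\tp(P)$ is a ratio of partition functions
of two subforests of $\cT$, so its bit-length is polynomial in $|\cT|$ and the
input size. This gives the stated running time.

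\medskip\noindent\emph{The error.}
For $P\in\cT$ let $\tA(P)=\prod_{i\le|P|}\tp(P_i)$. By \eqref{eq:rec},
\[
p(P)-\tp(P)=-\lambda\,p(P)\,\tp(P)\sum_{Q\text{ a child of }P}\big(p(Q)-\tp(Q)\big).
\]
Iterating this from the root and applying Cauchy--Schwarz,
\begin{align}
|p_G(v)-\tp(P_0)|
&\le\sum_{P\in\partial\cT}\lambda^{|P|}A(P)\tA(P^-)\notag\\
&\le\Big(\sum_{P\in\partial\cT}\lambda^{|P|}A(P)^2\Big)^{1/2}
\Big(\sum_{P\in\partial\cT}\lambda^{|P|}\tA(P^-)^2\Big)^{1/2}.\label{eq:CS}
\end{align}
On $\partial\cT$ we have $X(P)\le\tau^\gamma X(P)^{1-\gamma}$. By \eqref{eq:AX} and
\eqref{eq:pathsum}, the first sum in \eqref{eq:CS} is at most
$72\sqrt n\,\tau^\gamma$.

For the second sum, the recursion gives
$\tp(P)=\tp(P)^2\big(1+\lambda\sum_Q\tp(Q)\big)$. Iterating this from the root shows
that $\sum_{P\in\cT}\lambda^{|P|}\tA(P)^2=\tp(P_0)\le1$. Each node has at most $n$
children, so the second sum is at most $n$. The error is therefore at most
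$(72n^{3/2}\tau^\gamma)^{1/2}\le\delta$.
\end{proof}

\section{Local Uniformity for Sets}\label{sec:sets}

Here we prove Lemma \ref{lem:sets}. We first show that, in every graph, the true
probabilities nearly solve \eqref{eq:mf}. We then delete the vertices of $S$ one at
a time and follow the minimum of the function $\Phi$ from \eqref{eq:Phi}.

The following bound on total influence is known; see \cite{AASV} for a general
form. We include its short proof.

\begin{lemma}\label{lem:influence}
For every graph $H$ and vertex $v$,
$\ \sum_{u\ne v}|p_{H-v}(u)-p_H(u)|\le1$.
\end{lemma}

\begin{proof}
Give each vertex $u$ a variable $y_u$, and let
\[
Z_H(y)=\sum_M\lambda^{|M|}\prod_{u\text{ unmatched}}y_u,
\qquad R_{H,v}(y)=Z_{H-v}(y)/Z_H(y).
\]
As in \eqref{eq:rec}, $1/R_{H,v}=y_v+\lambda\sum_{u\in N_H(v)}R_{H-v,u}$. Let
$g(H,v)$ be the $\ell_1$-norm of the gradient of $\ln R_{H,v}$ at $y\equiv1$.
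Differentiating,
\[
g(H,v)\le p_H(v)\Big(1+\lambda\sum_{u\in N_H(v)}p_{H-v}(u)\,g(H-v,u)\Big).
\]
By \eqref{eq:rec} and induction on the number of vertices, $g(H,v)\le1$. For
$u\ne v$, the coordinate $u$ of this gradient is $p_{H-v}(u)-p_H(u)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:sets}]
Let $H$ be an induced subgraph of $G$. The function $\Phi_H$ tends to infinity
whenever a coordinate tends to $0$ or to $\infty$. So it attains its minimum
$\Phi^*(H)$ at a positive vector $w^H$, all of whose slacks equal $1$. For the graph
with no vertices put $\Phi^*=0$.

By \eqref{eq:rec} and Lemma \ref{lem:influence}, the slacks of the vector $p_H$ lie
in $[1-\lambda,1+\lambda]\subseteq[1/2,3/2]$. Lemma \ref{lem:harnack} therefore
gives
\begin{equation}\label{eq:wp}
w^H_u\le2\,p_H(u)\qquad\text{for all }u\in V(H).
\end{equation}

Fix $v\in V(H)$ and let $b=1+\lambda\,w^{H-v}(N_H(v))$. Applying \eqref{eq:wp} to
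$H-v$ and using \eqref{eq:rec}, we get $b\le2/p_H(v)$. Now extend $w^{H-v}$ to $H$ by
giving $v$ the weight $1/b$. This shows that
\[
\Phi^*(H)\le\Phi^*(H-v)+1+\ln b,
\]
and hence
\[
\ln p_H(v)\le\ln(2e)+\Phi^*(H-v)-\Phi^*(H).
\]
Deleting the vertices of $S$ one by one and summing these inequalities,
\[
\ln\frac{Z_{G-S}}{Z_G}\le|S|\ln(2e)+\Phi^*(G-S)-\Phi^*(G).
\]
Next evaluate $\Phi_{G-S}$ at the restriction of $w^G$. The terms of $\Phi_G$ that
disappear are $-\ln w^G_v$ for $v\in S$, together with some positive terms. Thus
\[
\Phi^*(G-S)\le\Phi^*(G)+\sum_{v\in S}\ln w^G_v .
\]
Finally $w^G_v\le\frac{12}{11}w_v$ by Lemmas \ref{lem:weights} and
\ref{lem:harnack}, and $2e\cdot\frac{12}{11}<6$.
\end{proof}

\section{Comparison Argument for Larger Activities}\label{sec:comparison}

We now allow any $\lambda>0$. By Lemma \ref{lem:stieltjes}, the value
$p_G(v;\lambda)$ is determined by the values at smaller activities. We need a
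quantitative version in which the loss depends on the \emph{square root} of the
ratio of the activities. The construction uses the classical Chebyshev rational
functions; see \cite{BE}.

\begin{lemma}\label{lem:extrapolate}
Let $a,m\ge1$ be integers, and let $\lambda$ be rational with $\lambda a^2\ge2$. For
$1\le i\le m$ put $a_i=a(1+i/m)$ and $\lambda_i=a_i^{-2}\le a^{-2}$. In polynomial
time in $m$ and the bit-lengths of $a$ and $\lambda$, we can compute rationals
$c_1,\dots,c_m$ such that $\sum_i|c_i|\le22^m$ and, for every $G$ and $v$,
\[
\Big|p_G(v;\lambda)-\sum_{i=1}^mc_i\,p_G(v;\lambda_i)\Big|
\le2\exp\Big(-\frac m{a\sqrt\lambda}\Big).
\]
\end{lemma}

\begin{proof}
Let $\beta(\zeta)=\prod_i(a_i+\zeta)/(a_i-\zeta)$. The function
\[
\frac{\beta(\zeta)+\beta(-\zeta)}2
=\frac{\prod_i(a_i+\zeta)^2+\prod_i(a_i-\zeta)^2}{2\prod_i(a_i^2-\zeta^2)}
\]
is even in $\zeta$. So it is a rational function $r(s)$ of $s=-\zeta^2$, with
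rational coefficients, numerator of degree $m$, and denominator
$2\prod_i(a_i^2+s)$.

For $s\ge0$ the number $\zeta$ is purely imaginary, so $|\beta(\pm\zeta)|=1$ and
$|r(s)|\le1$. At $s_0=-1/\lambda$ take $\zeta=\lambda^{-1/2}<a$. Using
$(1+y)/(1-y)\ge e^{2y}$ for $0\le y<1$, and $a_i\le2a$, we get
$\beta(\zeta)\ge\exp(m/(a\sqrt\lambda))$. Since $\beta(-\zeta)=1/\beta(\zeta)$,
\begin{equation}\label{eq:r0}
r(s_0)\ge\max\Big\{1,\ \tfrac12\exp\big(m/(a\sqrt\lambda)\big)\Big\}.
\end{equation}

The function $(1-r(s)/r(s_0))/(1+\lambda s)$ has no pole at $s_0$ and vanishes at
infinity. Its poles are simple and lie at the points $s=-a_i^2$. Computing the
residues gives
\[
\frac{1-r(s)/r(s_0)}{1+\lambda s}=\sum_{i=1}^m\frac{c_i}{1+\lambda_is},
\qquad
c_i=\frac2{r(s_0)(\lambda a_i^2-1)}\prod_{j\ne i}\frac{a_j+a_i}{a_j-a_i}.
\]
For $s\ge0$ the left side differs from $1/(1+\lambda s)$ by at most $1/r(s_0)$.
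Integrating against the measure of Lemma \ref{lem:stieltjes} and using
\eqref{eq:r0} proves the error bound.

Finally, $r(s_0)\ge1$, $\lambda a_i^2-1\ge1$, $a_i+a_j\le4a$ and
$|a_j-a_i|=a|j-i|/m$. Hence
\[
\sum_i|c_i|\le\sum_{i=1}^m\frac{2(4m)^{m-1}}{(i-1)!\,(m-i)!}
=\frac{2(8m)^{m-1}}{(m-1)!}\le(8e)^m\le22^m.\qedhere
\]
\end{proof}

In both proofs below, $\delta$ is given by \eqref{eq:delta} and
\[
b=\lceil\log_2(8n/\delta)\rceil=O(\log(n/\eps)).
\]
By Section \ref{sec:reduction} it suffices to estimate $p_G(v;\lambda)$ within
$\delta$.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Set
\[
h=\lceil\sqrt\lambda\rceil,\qquad a=1536\,hb,\qquad m=ahb,\qquad K=6m .
\]
Then $K=a^2/256$, so that $1/(128K)=2/a^2$. Also
$K=O((1+\lambda)\log^2(n/\eps))$.

If $\lambda a^2<2$, Proposition \ref{prop:general} applies directly, with error
$4\sqrt n\,2^{-K}\le\delta$. Otherwise we apply it at each of the activities
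$\lambda_1,\dots,\lambda_m$ of Lemma \ref{lem:extrapolate}, and combine the results
with the coefficients $c_i$. The total error is at most
\[
2\exp\Big(-\frac m{a\sqrt\lambda}\Big)+22^m\cdot4\sqrt n\,2^{-6m}
\le2e^{-b}+4\sqrt n\,2^{-b}\le\delta .
\]
The running time is $n^{O(K)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:planar}]
Set
\[
a=\big\lceil\sqrt{2\cdot10^5d}\,\big\rceil,\qquad m=\lceil a\sqrt\lambda\rceil\,b .
\]
If $\lambda a^2<2$, Proposition \ref{prop:sparse} applies directly. Otherwise we
apply it at each $\lambda_i$ with accuracy $\delta'=\delta/(2\cdot22^m)$, and combine
the results as before. By Lemma \ref{lem:extrapolate} the error is at most
$2e^{-b}+\delta/2\le\delta$. Since $m=O((1+\sqrt{\lambda d})\log(n/\eps))$, the running
time is
\[
(n/\delta')^{O(\log2d)}=(n/\eps)^{O((1+\sqrt{\lambda d})\log2d)}.\qedhere
\]
\end{proof}

\section{Concluding Remarks}

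We have not obtained an FPTAS for all graphs. The proof of Theorem
\ref{thm:general} loses in two places. First, accuracy $2^{-K}$ requires activity
$O(1/K)$, and the extrapolation then forces $K$ to be of order $\log^2(n/\eps)$.
Second, we store all $n^{O(K)}$ monomials of the Taylor coefficients. Lemma
\ref{lem:uniform} ignores the cancellation between consecutive vertices of a walk,
whose deletions tend to have opposite effects. Exploiting it might reduce both
losses.

Both running times are exponential in a power of $\lambda$. Perfect matchings
correspond to $\lambda\to\infty$, so our results do not give a comparable
approximation for the permanent.

\end{document}
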